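\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[margin=1.03in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mod}{Mod}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}\newcommand{\cX}{\mathcal X}
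\newcommand{\cU}{\mathcal U}\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}\newcommand{\dd}{\mathrm d}
\title[Energy, isomonodromy, and bounded orbits]{Energy, isomonodromy, and bounded orbits of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57K20; Secondary 14D07, 14H30, 14H60, 58E20}
\keywords{Mapping class group, character variety, Higgs bundle, isomonodromic deformation, Prill's problem}
\begin{document}
\begin{abstract}
We prove that a semisimple complex representation of a closed surface group of genus $g\ge2$ and of rank $r<2\sqrt{g+1}$ has bounded mapping class group orbit if and only if it is unitary. For $r\le g^2-g+1$, the bounded orbits form a compact set, and every invariant probability measure on the character variety is carried by variations of Hodge structure. In the same range, and for $g\ge3$, a representation with finite orbit has integral eigenvalues in characteristic zero and finite image in positive characteristic. The proofs combine the Hamiltonian variation of the energy under isomonodromic transport with a quadratic lower bound for the degree of a cover whose fibers move in pencils.
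\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Nonabelian Hodge theory and isomonodromy}

A semisimple flat bundle on a compact Riemann surface $X$ carries a harmonic metric, which turns it into a Higgs bundle $(E,\Phi)$~\cite{Hit87,Don87,Cor88,Sim92}. The flat bundle is topological, whereas the metric and the Higgs field depend on $X$. One may therefore hold the monodromy fixed, vary the complex structure by a Beltrami differential $\mu$, and follow the harmonic metric.

The energy of the metric then becomes a function on Teichm\"uller space. Its differential is given by $\tr(\Phi^2)$~\cite{Wen07}. Toledo proved that it is plurisubharmonic~\cite{Tol12}, Kim--Wan--Zhang that its reciprocal is plurisuperharmonic~\cite{KWZ20}, and To\v si\'c described the kernel of its Levi form~\cite{Tos24}. Recent work relates this function to the geometry of the universal Higgs moduli space~\cite{Hit26,CTW25} and to $p$-curvature~\cite{LamLitt26}. The loci along which the Higgs bundle varies holomorphically are studied in~\cite{HSYZ26}.

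Cao~\cite[Theorem~1.2 and Corollary~3.1]{Cao26} showed that, even in the presence of irregular poles, isomonodromic transport changes the $L^2$ K\"ahler form by the complex Hessian of the Hamiltonian $2\Ima\int_X\tr(\Phi^2)\mu$. By taking $\mu=\bar\partial v$ for a vector field $v$ supported near a pole, he reduced this Hamiltonian to a residue and used it to realize gravitational instantons as Hitchin moduli spaces. We apply isomonodromic transport to the dynamics of mapping class groups. The same Hamiltonian appears in the first variation of the energy, and our Schiffer variations resemble his localization at a point. In~\cite{Cao26} the transport moves the metric. Here we describe the representations for which it cannot move the energy.

\subsection{Bounded and finite orbits}

Let $S$ be a closed oriented surface of genus $g\ge2$, with fundamental group $\pi$, mapping class group $\Mod$, and Teichm\"uller space $\cT$. The group $\Mod$ acts on the character variety $\cX_r$ of semisimple representations $\pi\to\GL_r(\C)$. An orbit is \emph{bounded} if it is relatively compact in the Euclidean topology. Unitary representations have bounded orbits, and their dynamics is well studied~\cite{Gol97,PX02}. The basic problem is whether there are other bounded orbits, or other invariant probability measures.

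For $\SL_2(\C)$, Biswas--Gupta--Mj--Whang proved that bounded orbits are unitary in genus at least two~\cite{BGMW22}. On punctured spheres this fails. Deroin--Tholozan and Tholozan--Toulisse found compact families of nonunitary representations which underlie a polarizable complex variation of Hodge structure for every complex structure~\cite{DT19,TT21}. Following them, we call such a representation a \emph{universal variation of Hodge structure}. As far as we know, on closed surfaces the problem has remained open in every rank $r\ge3$, however large the genus.

More is known about finite orbits. Answering questions of Kisin and Whang, Landesman--Litt proved that a complex representation with finite orbit and rank $r<\sqrt{g+1}$ has finite image~\cite{LL24a}. They extend the representation to a family of curves over a finite cover of moduli space, prove that the extension is rigid, and deduce integrality from the theory of companions. A bounded orbit has no such extension, and their argument requires coefficients of characteristic zero. Some restriction on the rank is necessary, since nonunitary finite orbits exist in large rank~\cite{KS16,LL24a}. For $g\ge3$, irreducible finite orbits are nevertheless expected to be of geometric origin, and hence integral and of Hodge type; see~\cite{Litt24}.

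We solve the problem of bounded orbits and invariant measures in every rank once the genus is large enough. In rank three the result covers every genus $g\ge2$.

\begin{theorem}\label{thm:unitary}
Let $g\ge2$ and $r<2\sqrt{g+1}$. A point of $\cX_r$ has bounded orbit if and only if it is conjugate to a unitary representation. Every $\Mod$-invariant Borel probability measure on $\cX_r$ is supported on the unitary representations.
\end{theorem}

The next two results hold in a range which is quadratic in the genus.

\begin{theorem}\label{thm:compact}
Let $g\ge2$ and $r\le g^2-g+1$. The union of all bounded orbits in $\cX_r$ is compact. Every minimal nonempty compact invariant set, and the support of every invariant probability measure, consists of universal variations of Hodge structure. Every finite-index subgroup of $\Mod$ has only finitely many fixed points in $\cX_r$.
\end{theorem}

\begin{theorem}\label{thm:finite}
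Let $g\ge3$ and $r\le g^2-g+1$. Let $k$ be a field, and suppose that the conjugacy class of $\rho:\pi\to\GL_r(k)$ has finite orbit under $\Mod$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $k$ has positive characteristic, then $\rho$ has finite image.
\item If $k$ has characteristic zero, then the eigenvalues of every $\rho(\gamma)$ are algebraic integers.
\item If $k$ has characteristic zero, $\rho$ is semisimple, and $r<2\sqrt{g+1}$, then $\rho$ has finite image.
\end{enumerate}
\end{theorem}

Table~\ref{tab:ranges} compares these statements with the results known to us. We do not determine the optimal ranks. We also treat only closed surfaces, whereas~\cite{BGMW22,LL24a} allow punctures and~\cite{LL24a} allows nonsemisimple complex representations.

\begin{table}[ht]
\centering\small
\begin{tabular}{@{}llll@{}}
\toprule
Hypothesis & Conclusion & Earlier range & This paper\\
\midrule
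Bounded orbit over $\C$ & Unitary & $\SL_2$~\cite{BGMW22} & $r<2\sqrt{g+1}$\\
Finite orbit over $\C$ & Finite image & $r<\sqrt{g+1}$~\cite{LL24a} & $r<2\sqrt{g+1}$\\
Finite orbit over $\C$ & Integral, of Hodge type & $r<\sqrt{g+1}$~\cite{LL24a} & $r\le g^2-g+1$\\
Finite orbit, characteristic $p$ & Finite image & none & $r\le g^2-g+1$\\
\bottomrule
\end{tabular}
\medskip
\caption{Semisimple representations of closed surface groups, $g\ge3$.}
\label{tab:ranges}
\end{table}

\subsection{Hamiltonian variation and spectral covers}

For $X\in\cT$ and $\rho\in\cX_r$, the harmonic metric decomposes the flat connection as $\cD=A+\Phi+\Phi^*$, with $A$ unitary. We write $\cE(X,\rho)=\|\Phi\|^2$ for the energy, and $\rho_\zeta\in\cX_r$ for the semisimplified monodromy of the flat connection
\[
 \cD_\zeta=A+\zeta^{-1}\Phi+\zeta\Phi^*,\qquad \zeta\in\C^*.
\]
Let $\cU_r\subset\cX_r$ be the set of representations whose energy is constant on $\cT$. The following theorem has no restriction on the rank.

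\begin{theorem}\label{thm:variation}
Let $g\ge2$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The function $\cE(\cdot,\rho)$ is plurisubharmonic. It is constant if and only if it is pluriharmonic, and this holds if and only if the equations
\begin{equation}\label{eq:eta}
 \bar\partial_A\eta=\mu\Phi,\qquad[\Phi,\eta]=0
\end{equation}
have a smooth solution $\eta\in\Omega^0(\End E)$ for every $X$ and every smooth Beltrami differential $\mu$ on $X$.
\item If $\rho\in\cU_r$, then each $\rho_\zeta$ is independent of $X$ and has bounded orbit.
\item If $\cK\subset\cX_r$ is nonempty, compact and invariant, then the supremum of $\cE$ on $\cT\times\cK$ is attained on $\cT\times(\cK\cap\cU_r)$. Every invariant probability measure on $\cX_r$ is supported in $\cU_r$.
\end{enumerate}
\end{theorem}

Part (i) is essentially contained in~\cite{Tol12,Tos24}. We include the calculation because the other two parts use it.

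When $\mu$ is a Schiffer variation at $p\in X$, a solution of~\eqref{eq:eta} gives a function on the spectral curve with poles only over $p$. Prill asked whether there is a cover of a curve of genus at least two in which every fiber moves in a pencil. Such covers exist in genus two~\cite{LL24c}. Clifford's theorem for vector bundles excludes covers of degree at most $g$, and Galois covers of degree less than $g^2$~\cite{LL23,LL24a}. Spectral covers are rarely Galois, and we prove a quadratic bound for arbitrary covers.

\begin{theorem}\label{thm:covers}
Let $f:\Sigma\to X$ be a nonconstant map of compact connected Riemann surfaces, with $X$ of genus $g\ge2$. If $h^0(\Sigma,\cO(f^*p))\ge2$ for infinitely many $p\in X$, then
\[
 \deg f\ge g^2-g+2.
\]
\end{theorem}

\subsection{Proof strategy and organization}

Sections~\ref{sec:harmonic}--\ref{sec:variation} prove Theorem~\ref{thm:variation}. The function $\cE/(1+\cE)$ is bounded and plurisubharmonic. Its maximum over an invariant compact set, and its integral against an invariant measure, descend to moduli space and are therefore constant. Section~\ref{sec:covers} proves Theorem~\ref{thm:covers} by multiplying the functions attached to different fibers. Products of $g-1$ such functions cannot span the function field, while the linear form of Kneser's theorem shows that each factor adds at least $g$ dimensions.

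It follows in Section~\ref{sec:bounded} that representations of constant energy have nilpotent Higgs field. Compactness of the nilpotent cone then gives Theorem~\ref{thm:compact}, and Schur's bound for commuting matrices gives Theorem~\ref{thm:unitary}. Section~\ref{sec:finite} applies the same spectral argument to harmonic maps into buildings. Appendix~\ref{app:PW} deduces a case of the Putman--Wieland conjecture.

\section{Harmonic bundles and their energy}\label{sec:harmonic}

\subsection{Normalization and notation}

A Hermitian metric $h$ on a flat bundle $(E,\cD)$ gives a decomposition $\cD=A+\Psi$, with $A$ unitary and $\Psi$ self-adjoint. In a holomorphic coordinate $z=x+iy$ we write $\Psi=\varphi\,\dd z+\varphi^*\dd\bar z$ and $\Phi=\varphi\,\dd z$. For endomorphism-valued one-forms we use the norm
\[
 \|a\,\dd z+b\,\dd\bar z\|^2=\int_X\tr(aa^*+bb^*)\,\dd x\,\dd y,
\]
with inner product linear in the first variable. The energy of $h$ is $\|\Phi\|^2$. The components of $A$ are denoted by $\nabla_z,\nabla_{\bar z}$, and we set
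\[
 D''\eta=\nabla_{\bar z}\eta\,\dd\bar z+[\varphi,\eta]\,\dd z,\qquad
 \mu\Phi=\mu\varphi\,\dd\bar z .
\]

For a Beltrami differential $\nu$ with $|\nu|<1$, let $X_\nu$ be the surface whose $(1,0)$-forms are spanned by $\dd z+\nu\,\dd\bar z$. The $(1,0)$-part of $\Psi$ on $X_\nu$ is
\begin{equation}\label{eq:newPhi}
 \frac{\varphi-\bar\nu\varphi^*}{1-|\nu|^2}\,(\dd z+\nu\,\dd\bar z).
\end{equation}
The energy of $h$ on $X_\nu$ is therefore
\begin{equation}\label{eq:newenergy}
 \int_X\frac{(1+|\nu|^2)\tr(\varphi\varphi^*)-2\Rea(\nu\tr\varphi^2)}{1-|\nu|^2}\,\dd x\,\dd y .
\end{equation}

\subsection{Results from nonabelian Hodge theory}

We use the following facts from~\cite{Hit87,Don87,Cor88}, \cite[Sections~1--4]{Sim92} and~\cite[Sections~6--7]{Sim94}.
\begin{enumerate}[label=(H\arabic*)]
\item A semisimple flat bundle has a metric of least energy, the harmonic metric. It satisfies
\[
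 \nabla_{\bar z}\varphi=0,\qquad[\nabla_z,\nabla_{\bar z}]+[\varphi,\varphi^*]=0 .
\]
The Higgs bundle $(E,\Phi)$ is determined up to isomorphism by $\rho$. If $\rho$ is irreducible, every holomorphic endomorphism commuting with $\Phi$ is scalar.
\item A $\Phi$-invariant holomorphic subbundle of a harmonic bundle has degree at most zero. In the case of equality it is also $\Phi^*$-invariant.
\item For fixed $X$, the function $\cE(X,\cdot)$ is continuous and proper on $\cX_r$. The set of representations with nilpotent Higgs field is compact.
\item A semisimple representation underlies a polarizable complex variation of Hodge structure on $X$ if and only if $(E,\zeta\Phi)\cong(E,\Phi)$ whenever $|\zeta|=1$.
\end{enumerate}

Passing from a flat bundle to a flat subbundle and its quotient replaces $\Psi$ by its diagonal blocks. Thus $\cE(X,\rho)$ is at most the energy of any metric on any flat bundle with semisimplification $\rho$.

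By~\eqref{eq:newenergy}, the ratio $\cE(X_\nu,\rho)/\cE(X,\rho)$ tends to one as $\sup|\nu|\to0$, uniformly over nonunitary $\rho$. Hence $\cE$ is jointly continuous. It satisfies $\cE(\gamma X,\gamma\rho)=\cE(X,\rho)$ for $\gamma\in\Mod$, so $\cU_r$ is closed and invariant. Properness also gives
\begin{equation}\label{eq:boundedenergy}
 \sup_{X\in\cT}\cE(X,\rho)<\infty\quad\Longrightarrow\quad\rho\text{ has bounded orbit}.
\end{equation}

\section{Variation of the energy}\label{sec:variation}

The change of the harmonic metric does not contribute to the first variation of the energy. In the second variation it removes the exact part of $\mu\Phi$.

\subsection{The Hamiltonian and the Levi form}

\begin{proposition}\label{prop:levi}
The function $\cE(\cdot,\rho)$ is smooth. Put $\cE(t)=\cE(X_{t\mu},\rho)$ for small $t\in\C$, and let $D''\eta$ be the orthogonal projection of $\mu\Phi$ to the image of $D''$. At $t=0$,
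\begin{equation}\label{eq:variations}
 \partial_t\cE=-\int_X\mu\tr(\varphi^2)\,\dd x\,\dd y,\qquad
 \partial_t\partial_{\bar t}\cE=2\|\mu\Phi-D''\eta\|^2 ,
\end{equation}
and
\begin{equation}\label{eq:CS}
 2|\partial_t\cE|^2\le\cE\,\partial_t\partial_{\bar t}\cE .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: The linearized operator.}
Put $Q(a,b)=\langle D''a,D''b\rangle$ and $Q(a)=Q(a,a)$. Integration by parts and (H1) give
\[
 \|\nabla_za\|^2-\|\nabla_{\bar z}a\|^2=\|[\varphi,a]\|^2-\|[\varphi^*,a]\|^2 .
\]
Thus $Q(a^*)=Q(a)$, and by polarization $Q(a^*,b^*)=\overline{Q(a,b)}$. The operator $D''^*D''$ is elliptic, so $\eta$ exists and is smooth. Up to a constant factor, this operator is the linearization of the harmonic metric equation. For irreducible $\rho$ its kernel consists of the constant scalars, to which the equation is automatically orthogonal. The implicit function theorem, applied to each irreducible summand, gives harmonic metrics depending smoothly on the complex structure.

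\emph{Step 2: The second-order expansion.}
Write a nearby metric as $he^{2\sigma}$, with $\sigma$ self-adjoint. Equivalently, keep $h$ and replace $\cD$ by $e^\sigma\cD e^{-\sigma}$. This replaces $\varphi$ by
\[
 \varphi-\nabla_z\sigma+\tfrac12[\sigma,[\sigma,\varphi]]+O(\sigma^3).
\]
Substitute in~\eqref{eq:newenergy} with $\nu=t\mu$. The term linear in $\sigma$ alone vanishes because $\nabla_{\bar z}\varphi=0$. Up to terms of third order in $(t,\sigma)$, the energy is
\[
 \cE(0)-2\Rea\Bigl(t\int_X\mu\tr(\varphi^2)\,\dd x\,\dd y\Bigr)
 +2|t|^2\|\mu\Phi\|^2+4\Rea\langle t\mu\Phi,D''\sigma\rangle+Q(\sigma).
\]
Set $\tau=t\eta+\bar t\eta^*$. By Step~1 the last two terms equal
\[
 4\Rea Q(t\eta,\sigma)+Q(\sigma)=2Q(\tau,\sigma)+Q(\sigma)=Q(\sigma+\tau)-Q(\tau).
\]
The harmonic metric minimizes the energy, so it is given by
\begin{equation}\label{eq:sigma}
 \sigma=-(t\eta+\bar t\eta^*)+O(|t|^2),
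\end{equation}
up to a self-adjoint element of $\ker D''$. Such an element is $\cD$-parallel. The coefficient of $|t|^2$ in $Q(\tau)$ is $2Q(\eta)$. Hence $\partial_t\partial_{\bar t}\cE=2\|\mu\Phi\|^2-2\|D''\eta\|^2$, which proves~\eqref{eq:variations}.

\emph{Step 3: The inequality.}
Integration by parts gives $\langle D''\eta,\Phi^*\rangle=0$. Thus $\partial_t\cE=-\langle\mu\Phi-D''\eta,\Phi^*\rangle$, and~\eqref{eq:CS} follows from the Cauchy--Schwarz inequality.
\end{proof}

The curves $t\mapsto X_{t\mu}$ are holomorphic and represent all tangent vectors to $\cT$. Proposition~\ref{prop:levi} therefore proves Theorem~\ref{thm:variation}(i). Since the energy is additive and plurisubharmonic, the irreducible summands of a representation of constant energy also have constant energy.

\subsection{Transport of the twistor family}

\begin{proof}[Proof of Theorem~\ref{thm:variation}\textup{(ii)}]
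Join two points of $\cT$ by a smooth path of complex structures. At a given point of the path, let $\mu$ be its derivative and let $\eta$ solve~\eqref{eq:eta}. We work in the gauge in which $h$ is constant, with $t$ real. By~\eqref{eq:sigma}, $\dot\cD=\cD(\eta+\eta^*)$. Its skew-adjoint and self-adjoint parts are
\[
 \dot A=[\Phi,\eta^*]+[\Phi^*,\eta],\qquad\dot\Psi=\dd_A(\eta+\eta^*).
\]
The first equation in~\eqref{eq:eta} gives $\nabla_z\eta^*=\bar\mu\varphi^*$. Differentiating~\eqref{eq:newPhi}, we obtain
\[
 \dot\Phi=\bigl(\nabla_z\eta+\nabla_z\eta^*-\bar\mu\varphi^*\bigr)\dd z+\mu\varphi\,\dd\bar z=\dd_A\eta .
\]
Since $[\Phi,\eta]=[\Phi^*,\eta^*]=0$, it follows that
\[
 \dot\cD_\zeta=[\Phi,\eta^*]+[\Phi^*,\eta]+\zeta^{-1}\dd_A\eta+\zeta\,\dd_A\eta^*
 =\cD_\zeta\bigl(\zeta^{-1}\eta+\zeta\eta^*\bigr).
\]
This is an infinitesimal gauge transformation. The traces of the holonomies of $\cD_\zeta$ are therefore constant along the path, and $\rho_\zeta$ is independent of $X$.

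The self-adjoint part of $\cD_\zeta$ with respect to $h$ has $(1,0)$-component $\frac12(\zeta^{-1}+\bar\zeta)\Phi$. Thus
\[
 \cE(X,\rho_\zeta)\le\tfrac14|\zeta^{-1}+\bar\zeta|^2\,\cE(X,\rho)
\]
for every $X$. The right side is constant, so~\eqref{eq:boundedenergy} applies.
\end{proof}

\subsection{The maximum principle on moduli space}

\begin{proof}[Proof of Theorem~\ref{thm:variation}\textup{(iii)}]
Put $\psi=\cE/(1+\cE)$, a continuous function with values in $[0,1)$. By~\eqref{eq:CS},
\begin{equation}\label{eq:psi}
 \partial_t\partial_{\bar t}\psi
 =\frac{\partial_t\partial_{\bar t}\cE}{(1+\cE)^2}-\frac{2|\partial_t\cE|^2}{(1+\cE)^3}
 \ge\frac{\partial_t\partial_{\bar t}\cE}{(1+\cE)^3}\ge0 .
\end{equation}
A bounded continuous $\Mod$-invariant plurisubharmonic function on $\cT$ is constant. Indeed, it descends to the smooth quasi-projective moduli space of curves with level-three structure, and extends as a plurisubharmonic function to a smooth compactification.

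Apply this to $X\mapsto\max_{\rho\in\cK}\psi(X,\rho)$. If $\rho_0$ realizes the maximum at one point $X_0$, then $\psi(\cdot,\rho_0)$ attains its supremum over $\cT$ at $X_0$. It is therefore constant, and $\rho_0\in\cU_r$.

If $m$ is an invariant probability measure, the function $X\mapsto\int\psi(X,\rho)\,\dd m(\rho)$ is constant for the same reason. Fix a holomorphic map from a neighborhood of the closed unit disk to $\cT$. The boundary mean of $\psi(\cdot,\rho)$ minus its value at the center is a continuous nonnegative function of $\rho$. Its integral against $m$ is zero, so it vanishes on the support of $m$. For $\rho$ in this support, $\psi(\cdot,\rho)$ is thus pluriharmonic. By~\eqref{eq:psi}, so is $\cE(\cdot,\rho)$, and part (i) gives $\rho\in\cU_r$.
\end{proof}

\section{Covers whose fibers move in pencils}\label{sec:covers}

In this section $X$ is any compact Riemann surface of genus $g\ge2$, with canonical bundle $K_X$ and function field $F$.

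\subsection{Sections with a moving pole}

The following lemma is a form of the Clifford-type bound used by Landesman--Litt~\cite[Section~6]{LL24b}. We give a proof by determinants.

\begin{lemma}\label{lem:rank}
Let $W$ be a vector bundle on $X$ and $P\subset X$ an infinite set. For each $p\in P$, let $s_p$ be a meromorphic section of $W$ whose only pole is a simple pole at $p$. If $U\subset W$ is the subbundle generically spanned by the $s_p$, then
\[
 \rk U+\deg U\ge g .
\]
\end{lemma}

\begin{proof}
Let $n=\rk U$, and choose $p_1,\dots,p_n\in P$ so that the $s_{p_i}$ form a generic basis of $U$. Suppose that $n+\deg U<g$. The line bundles
\[
 M_i=\det U\otimes\cO\Bigl(\sum_{j\ne i}p_j\Bigr)
\]
then have degree at most $g-2$, so $H^0(K_X\otimes M_i^{-1})\ne0$. By Riemann--Roch, $H^0(M_i(q))=H^0(M_i)$ for all but finitely many $q$. Choose $q\in P$ with this property for every $i$, distinct from the $p_j$, and such that the $s_{p_j}(q)$ form a basis of $U_q$.

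The section $s_q\wedge\bigwedge_{j\ne i}s_{p_j}$ of $M_i(q)$ has no pole at $q$. By Cramer's rule, all coordinates of $s_q$ in the frame $(s_{p_j})$ are regular at $q$. This contradicts the hypothesis.
\end{proof}

\subsection{The quadratic bound}

For $F$-subspaces $V,V'$ of a field extension $L$, write $VV'$ for the span of the products. All dimensions below are over $F$. We use the linear Kneser theorem of Hou--Leung--Xiang~\cite{HLX02}: if $L/F$ is finite and separable, $V,V'$ are nonzero, and $H=\{x\in L:xVV'\subset VV'\}$, then
\begin{equation}\label{eq:kneser}
 \dim VV'\ge\dim V+\dim V'-\dim H .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:covers}]
We may assume that $d=\deg f$ is minimal among the covers of $X$ satisfying the hypothesis. Let $L=\C(\Sigma)$. For infinitely many $p$, choose a nonconstant function $s_p\in H^0(\cO(f^*p))$.

\emph{Step 1: A general set of poles.}
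There is an infinite set $P$ of such points for which
\begin{equation}\label{eq:general}
 H^0(X,\cO(D))=\C\quad\text{for every effective $D$ supported on $P$ with $\deg D\le g$}.
\end{equation}
Indeed, suppose that a finite set has this property. For each of the finitely many effective divisors $D$ of degree less than $g$ supported on it, $h^0(K_X(-D))=g-\deg D$. If $p$ is not a zero of the Wronskian of this linear system, then $h^0(K_X(-D-jp))=g-\deg D-j$ for $j\le g-\deg D$. By Riemann--Roch, $h^0(\cO(D+jp))=1$. All but finitely many points can therefore be added to the set, and we continue inductively.

Let $V\subset L$ be the $F$-span of $1$ and the $s_p$ with $p\in P$.

\emph{Step 2: The space $V^{g-1}$ is proper.}
Otherwise $L$ has an $F$-basis $m_1,\dots,m_d$ consisting of monomials of degree at most $g-1$ in the $s_p$. We have $m_i\in H^0(\cO(f^*D_i))$, where $D_i$ is effective, supported on $P$, and of degree at most $g-1$. Choose $q\in P$ outside the $D_i$, the branch locus of $f$, and the zeros of the discriminant of this basis. The $m_i$ then restrict to a basis of the functions on $f^{-1}(q)$.

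The function $\Tr_{L/F}(m_is_q)$ is a section of $\cO(D_i+q)$, so it is constant by~\eqref{eq:general}. Let $c(y)$ be the coefficient of $z^{-1}$ in $s_q$ at $y\in f^{-1}(q)$, where $z$ is a coordinate centered at $q$. Then
\[
 \sum_{y\in f^{-1}(q)}m_i(y)\,c(y)=0\qquad(i=1,\dots,d).
\]
Hence every $c(y)$ vanishes and $s_q$ is constant, a contradiction.

\emph{Step 3: The stabilizer.}
The set $H=\{x\in L:xV^{g-1}\subset V^{g-1}\}$ is an $F$-subalgebra of $L$, and hence an intermediate field. Since $1\in V^{g-1}\ne L$, we have $H\ne L$. We claim that
\begin{equation}\label{eq:increment}
 \dim HV-\dim H\ge g .
\end{equation}
The field $H$ corresponds to a cover of $X$ of degree less than $d$. If $s_p\in H$, its poles on that cover are bounded by the fiber over $p$. Minimality of $d$ thus shows that $s_p\notin H$ for all but finitely many $p\in P$. For these points put
\[
 s_p'=s_p-[L:H]^{-1}\Tr_{L/H}(s_p).
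\]
This is a nonzero section of $\cO(f^*p)$ with $\Tr_{L/H}(s_p')=0$, so it is nonconstant. As a meromorphic section of $f_*\cO_\Sigma$, it has a simple pole at $p$ and no other pole.

The pullback of $f_*\cO_\Sigma$ to a Galois closure of $f$ injects into a trivial bundle. Every subbundle of $f_*\cO_\Sigma$ therefore has degree at most zero. By Lemma~\ref{lem:rank}, the $s_p'$ span a space of dimension at least $g$. They lie in the kernel of the surjection $\Tr_{L/H}:HV\to H$, which proves~\eqref{eq:increment}.

\emph{Step 4: Growth of the powers.}
For $1\le j\le g-1$, the stabilizer of $HV^j$ contains $H$ and preserves $HV^{g-1}=V^{g-1}$. It is therefore equal to $H$. Applying~\eqref{eq:kneser} to $HV^{j-1}$ and $HV$, and using~\eqref{eq:increment}, gives
\[
 \dim HV^j\ge\dim HV^{j-1}+g .
\]
Hence $d>\dim V^{g-1}\ge\dim H+g(g-1)\ge g^2-g+1$.
\end{proof}

\subsection{Schiffer variations and spectral curves}

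For $p\in X$, choose a coordinate $z$ centered at $p$ and a cutoff function $\chi$, supported in the coordinate disk and equal to one near $p$. Put
\[
 v_p=\chi z^{-1}\partial_z,\qquad\mu_p=\bar\partial v_p\quad\text{on }X\setminus\{p\}.
\]
The Beltrami differential $\mu_p$ is smooth and supported on an annulus. By Stokes' theorem, its pairing with a holomorphic quadratic differential is a nonzero multiple of the value at $p$. Its class in $H^1(X,T_X)$ is therefore nonzero.

By an \emph{$r$-valued meromorphic section} of a vector bundle on $X$ we mean a Galois-invariant unordered $r$-tuple of meromorphic sections of its pullback to a finite Galois branched cover.

\begin{proposition}\label{prop:spectral}
Let $\{\lambda_1,\dots,\lambda_r\}$ be an $r$-valued holomorphic section of $K_X$, with $r\le g^2-g+1$. Suppose that for every $p\in X$ it is the first component of an $r$-valued meromorphic section $\{(\lambda_i,s_i)\}$ of $K_X\oplus\cO$ for which the functions $s_i-\lambda_i(v_p)$ are bounded. Then every $\lambda_i$ is zero.
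\end{proposition}

\begin{proof}
Suppose that $\lambda_1\ne0$. The stabilizer of $\lambda_1$ in the Galois group defines a connected cover $f:\Sigma\to X$ of degree at most $r$, independent of $p$. Let $s$ be the sum of the $s_i$ over the $n\ge1$ indices with $\lambda_i=\lambda_1$. It descends to a meromorphic function on $\Sigma$, and $s-n\lambda_1(v_p)$ is bounded. If $p$ avoids the branch locus and the images of the zeros of $\lambda_1$, the polar divisor of $s$ is exactly $f^*p$. This contradicts Theorem~\ref{thm:covers}.
\end{proof}

\section{Bounded orbits and invariant measures}\label{sec:bounded}

\subsection{Nilpotence of the Higgs field}

Let $\rho\in\cU_r$ and $X\in\cT$. For $p\in X$, let $\eta_p$ solve~\eqref{eq:eta} with $\mu=\mu_p$, and put
\begin{equation}\label{eq:sp}
 s_p=\Phi(v_p)-\eta_p .
\end{equation}
Then $s_p$ is holomorphic away from $p$ and commutes with $\Phi$. At $p$ it has at most a simple pole, with leading coefficient $\varphi(p)$.

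The joint eigenvalues $(\lambda_i,s_i)$ of $(\Phi,s_p)$ form an $r$-valued meromorphic section of $K_X\oplus\cO$. The differences $s_i-\lambda_i(v_p)$ are the eigenvalues of $-\eta_p$, so they are bounded. Proposition~\ref{prop:spectral} gives the following statement.

\begin{corollary}\label{cor:nilpotent}
If $r\le g^2-g+1$ and $\rho\in\cU_r$, then the Higgs field of $\rho$ is nilpotent on every $X\in\cT$.
\end{corollary}

\subsection{Compactness and Hodge structures}

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
By Corollary~\ref{cor:nilpotent} and (H3), there is a constant $C$ such that $\cE\le C$ on $\cT\times\cU_r$. Apply Theorem~\ref{thm:variation}(iii) to the closure of a bounded orbit. Together with~\eqref{eq:boundedenergy}, this identifies the union of all bounded orbits with
\[
 \{\rho\in\cX_r:\cE(X,\rho)\le C\text{ for every }X\in\cT\}.
\]
This set is compact by (H3).

Let $\rho\in\cU_r$ and $X\in\cT$. By Theorem~\ref{thm:variation}(ii), every $\rho_\zeta$ belongs to this compact set. For $\gamma\in\pi$, the holomorphic function $\zeta\mapsto\tr\rho_\zeta(\gamma)$ on $\C^*$ is therefore bounded, and hence constant. Thus $\rho_\zeta=\rho$. When $|\zeta|=1$, the connection $\cD_\zeta$ corresponds to the Higgs bundle $(E,\zeta^{-1}\Phi)$. By (H4), $\rho$ underlies a variation of Hodge structure on $X$. So $\cU_r$ consists of universal variations of Hodge structure.

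By Theorem~\ref{thm:variation}(iii), the closed invariant set $\cU_r$ contains the support of every invariant probability measure. It meets every minimal nonempty compact invariant set, and therefore contains it. Finally, the fixed locus of a finite-index subgroup is a closed algebraic subset of the affine variety $\cX_r$. Its points have finite orbits, so it is compact, and hence finite.
\end{proof}

\subsection{Vanishing of the Higgs field}

Landesman--Litt proved that a variation of Hodge structure of rank less than $2\sqrt{g+1}$ which persists on a general nearby curve is unitary~\cite{LL24b}. In our setting the sections~\eqref{eq:sp} give a short direct proof of this step.

\begin{proof}[Proof of Theorem~\ref{thm:unitary}]
The unitary representations form a compact invariant set, and they are exactly the representations of energy zero. By Theorem~\ref{thm:variation}(iii), it suffices to prove that $\Phi=0$ for $\rho\in\cU_r$. We may assume that $\rho$ is irreducible. The hypothesis implies $r\le g^2-g+1$, so $\Phi$ is nilpotent.

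Suppose that $\Phi\ne0$, and let $P$ be the set of points where it does not vanish. For $p\in P$, the section $s_p$ has a simple pole. Its trace has none, since $\tr\varphi(p)=0$. After subtracting a constant scalar we may assume that $s_p$ is trace-free.

For distinct $p,q\in P$, the commutator $[s_p,s_q]$ has at most simple poles at $p$ and $q$. The leading coefficient at $p$ is $[\varphi(p),s_q(p)]=0$, and likewise at $q$. The commutator is thus holomorphic and trace-free, and it commutes with $\Phi$. It vanishes by (H1).

Let $U\subset\End E$ be the subbundle generically spanned by the $s_p$. Then $U\oplus\cO\cdot\mathrm{Id}$ consists of commuting endomorphisms. By Schur's theorem~\cite{Sch05}, a commuting space of $r\times r$ complex matrices has dimension at most $r^2/4+1$. Hence $\rk U\le r^2/4$.

The Higgs field $\ad\Phi$ of the harmonic bundle $\End E$ annihilates $U$, so $\deg U\le0$ by (H2). Suppose that equality holds. Then $\ad\varphi^*$ preserves $U$, and its restriction is the adjoint of $\ad\varphi|_U=0$. Since $\varphi(p)\in U_p$, we obtain $[\varphi^*(p),\varphi(p)]=0$. A normal nilpotent matrix is zero, so this is impossible. Thus $\deg U\le-1$, and Lemma~\ref{lem:rank} gives
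\[
 g\le\rk U+\deg U\le r^2/4-1,
\]
contrary to the hypothesis.
\end{proof}

\section{Finite orbits over arbitrary fields}\label{sec:finite}

Over a nonarchimedean field, the eigenvalues of the Higgs field are replaced by the differentials of a harmonic map into a building. A finite orbit extends this map over families of curves, and the extension supplies the functions required by Proposition~\ref{prop:spectral}.

\subsection{Harmonic maps into buildings}

Let $K$ be a nonarchimedean local field and $\Delta$ the Bruhat--Tits building of $\PGL_r(K)$. It is locally finite. Its apartments are copies of $\{x\in\R^r:\sum x_i=0\}$, whose coordinates are well defined up to permutation and translation.

Let $Y$ be a compact K\"ahler manifold and $\phi:\pi_1(Y)\to\PGL_r(K)$ an irreducible representation. It fixes no point at infinity of $\Delta$. Hence there is an equivariant Lipschitz map $u:\widetilde Y\to\Delta$ of least energy~\cite[Section~2]{KoS97}. By~\cite[Theorem~6.4 and Section~7]{GS92}, outside a closed singular set of Hausdorff codimension at least two, $u$ maps locally into an apartment and its coordinates $u_1,\dots,u_r$ are pluriharmonic.

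The elementary symmetric functions of the forms $\Theta_i=\partial u_i$ are bounded holomorphic symmetric differentials, so they extend across the singular set. We denote by $\Theta(u)$ the resulting $r$-valued holomorphic one-form on $Y$; compare~\cite{Kat97,Eys04,Kli13}. It determines the energy of $u$. If it vanishes, $u$ is constant and $\phi$ has bounded image.

We also use two standard properties of harmonic maps into buildings~\cite[Sections~2 and~5]{GS92}. The squared distance between two such maps is subharmonic. The Lipschitz constant of such a map on a smaller disk is bounded by a multiple of the diameter of its image.

\begin{lemma}\label{lem:restriction}
Let $Y\to B$ be a smooth projective family of curves over a compact curve, and suppose that $\phi$ is irreducible on the fibers. For every fiber $X$ and every equivariant harmonic map $u':\widetilde X\to\Delta$, the pullback of $\Theta(u)$ to $X$ equals $\Theta(u')$.
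\end{lemma}

\begin{proof}
Consider first two harmonic maps from a disk which are at constant distance. By local finiteness and Baire's theorem, on a smaller disk each takes values in a single closed simplex. The two simplices lie in a common apartment. A harmonic map to Euclidean space of constant norm is constant, so the two maps differ there by a translation. Their $r$-valued forms agree on this disk, and hence everywhere. Two equivariant harmonic maps on $\widetilde X$ are at constant distance by subharmonicity. Thus $\Theta(u')$ is independent of $u'$.

The singular set of $u$ has Hausdorff dimension at most two, so it meets almost every fiber in a set of zero length. On such a fiber, $d^2(u,u')$ is Lipschitz and is subharmonic outside that set. It is therefore subharmonic everywhere, and hence constant. The preceding paragraph proves the lemma for this fiber. Moreover, the restriction of $u$ has the same energy as $u'$, so it is harmonic.

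Approximate an arbitrary fiber $X$ by such fibers $X_n$. The least energy is continuous in the complex structure, by quasiconformal comparison, and the energy is lower semicontinuous. Hence $u|_X$ is harmonic. Choose a point of $\widetilde X$ whose image lies in an open simplex $\tau$ of the largest possible dimension. A disk about this point is mapped into $\tau$. Near its image, $\Delta$ is the product of $\tau$ and a cone.

In local product coordinates on $Y$, both components of $u|_{X_n}$ are harmonic and converge uniformly. The first converges in $C^1$ on a smaller disk. The second converges to the vertex, so its Lipschitz constant there tends to zero. Thus $\Theta(u|_{X_n})\to\Theta(u|_X)$ on this disk. By continuity of $\Theta(u)$, its pullback to $X$ agrees with $\Theta(u|_X)$ on the disk, and hence everywhere.
\end{proof}

\subsection{Boundedness at nonarchimedean places}

\begin{proposition}\label{prop:local}
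Let $g\ge3$ and $r\le g^2-g+1$. If $\rho:\pi\to\GL_r(K)$ is absolutely irreducible and its conjugacy class has finite orbit, then every eigenvalue of every $\rho(\gamma)$ has absolute value one.
\end{proposition}

\begin{proof}
\emph{Step 1: Complete curves in moduli space.}
Let $\Gamma$ be the intersection of the stabilizer of the class of $\rho$ with the level-three subgroup of $\Mod$. The smooth quasi-projective variety $\cT/\Gamma$ is finite over the coarse moduli space $M_g$ and carries a universal curve. For $g\ge3$, the Satake compactification of $M_g$ is projective and its boundary has codimension at least two~\cite[Chapter~2]{HM98}. Its normalization in the function field of $\cT/\Gamma$ has the same properties.

Fix $X\in\cT$ and $p\in X$. General hypersurfaces of large degree, passing through $X$ and tangent there to $[\mu_p]$, cut out a smooth curve which misses the boundary. We obtain a complete curve $B\subset\cT/\Gamma$ and a smooth projective family $Y\to B$ with fiber $X$ and Kodaira--Spencer class $[\mu_p]$.

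The group $\pi_1(Y)$ acts on its normal subgroup $\pi$ by automorphisms whose outer classes lie in $\Gamma$. By Schur's lemma, each is implemented on $\rho$ by a unique element of $\PGL_r(K)$. The projectivization of $\rho$ therefore extends to $\phi:\pi_1(Y)\to\PGL_r(K)$.

\emph{Step 2: The spectral functions.}
Let $u'$ be an equivariant harmonic map on $\widetilde X$, and write $\Theta(u')=\{\lambda_i\}$. These forms do not depend on $p$. Let $u$ be a harmonic map for $\phi$. The restriction of $\Theta(u)$ along $X$ is an $r$-valued holomorphic section $\{\Theta_i\}$ of $T^*Y|_X$. By Lemma~\ref{lem:restriction}, its image in $K_X$ is $\{\lambda_i\}$.

The Kodaira--Spencer class is the extension class of
\[
 0\longrightarrow T_X\longrightarrow TY|_X\longrightarrow\cO\longrightarrow0 .
\]
Hence there is a smooth section $w$ of $TY|_X$ with $\bar\partial w=\mu_p$. The section $v_p-w$ is meromorphic. Put $s_i=\Theta_i(v_p-w)$. Then $s_i-\lambda_i(v_p)=-\Theta_i(w)$ is bounded. Since $p$ was arbitrary, Proposition~\ref{prop:spectral} gives $\Theta(u')=0$. The image of $\rho$ in $\PGL_r(K)$ is therefore bounded, so the eigenvalues of each $\rho(\gamma)$ have a common absolute value.

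\emph{Step 3: The determinant.}
The character $\det\rho$ is fixed by a power of every Dehn twist. It thus vanishes on a finite-index subgroup of $H_1(S;\Z)$ and has finite order. The common absolute value is consequently one.
\end{proof}

\subsection{Integrality and finiteness}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Let $x$ be an eigenvalue of some $\rho(\gamma)$, and suppose that it is not integral over the prime ring. The element $x$ and the matrix entries of $\rho$ lie in a finitely generated field $k_0$. As in~\cite{Tits72}, we embed $k_0$ in a nonarchimedean local field $K$ so that $|x|>1$. If $x$ is algebraic over the prime field, the characteristic is zero and we begin with a finite place of $\Q(x)$ at which $x$ is not integral. Otherwise we send $x$ to a transcendental element of $\Q_2$ or $\mathbb F_p((t))$ of absolute value greater than one. Local fields have infinite transcendence degree, so the embedding extends to $k_0$ after a finite extension.

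After a further finite extension, the Jordan--H\"older factors of $\rho$ over $K$ are absolutely irreducible. Conjugacy of representations is unaffected by field extension, so these factors have finite orbits. One of them has $x$ as an eigenvalue, contrary to Proposition~\ref{prop:local}. All eigenvalues are therefore integral over the prime ring, which proves (ii).

In characteristic $p$, the eigenvalues are then roots of unity, and unipotent matrices have finite order. The image of $\rho$ is a finitely generated linear torsion group. It is finite by the Burnside--Schur theorem, which holds in every characteristic~\cite[Section~9]{Lam01}. This proves (i).

For (iii), embed a finitely generated field of definition in $\C$. By (ii), the traces of $\rho$ are algebraic integers in this field, so they lie in a number field. The conjugate of $\rho$ by any automorphism of $\C$ is semisimple with finite orbit, and is unitary by Theorem~\ref{thm:unitary}. All conjugates of all traces thus have absolute value at most $r$, so there are only finitely many traces. The trace form is nondegenerate on the semisimple algebra spanned by $\rho(\pi)$. An element of $\rho(\pi)$ is therefore determined by its pairings with a basis chosen from $\rho(\pi)$, and the image is finite.
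\end{proof}

\appendix
\section{An application to higher Prym representations}\label{app:PW}

Let $S'\to S$ be a connected finite unramified cover, corresponding to $\pi'\subset\pi$. The orientation-preserving automorphisms of $\pi$ which preserve $\pi'$ act on $H^1(S';\R)$. Putman--Wieland conjectured that every nonzero vector has infinite orbit, and related this to Ivanov's question on the abelianizations of finite-index subgroups of mapping class groups~\cite{PW13}. The conjecture fails in genus two~\cite{Mar22}. Landesman--Litt proved it for Galois covers of degree less than $g^2$, and their method covers arbitrary covers of degree at most $g$~\cite{LL24a}. Markovi\'c--To\v si\'c obtained a criterion in terms of the spectral gap from the second variation of the Hodge norm~\cite{MT24}.

\begin{corollary}
Let $g\ge2$. The Putman--Wieland conjecture holds for every connected unramified cover of $S$ of degree at most $g^2-g+1$, Galois or not.
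\end{corollary}

\begin{proof}
Suppose that a nonzero homomorphism $v:\pi'\to\R$ has finite orbit. For $t\in\R$, the induced representation $\rho^t=\operatorname{Ind}_{\pi'}^{\pi}e^{tv}$ is semisimple. Its rank is the degree of the cover, and its class has finite orbit. If $v(\gamma)\ne0$, the eigenvalue $e^{tv(\gamma)}$ of $\rho^t(\gamma)$ is unbounded in $t$. This contradicts the compactness in Theorem~\ref{thm:compact}.
\end{proof}

Applied to the example of~\cite{Mar22}, the same construction shows that in genus two the compactness in Theorem~\ref{thm:compact} fails for sufficiently large rank.

\end{document}
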